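\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{ques}[theorem]{Question}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Three-manifolds with nonnegative Ricci curvature at infinity]{Finite topological type for three-manifolds with nonnegative Ricci curvature at infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} We prove that a complete three-manifold with nonnegative Ricci curvature outside a compact set is the interior of a compact manifold whose boundary components are spheres, projective planes, tori or Klein bottles. More generally, this holds under the decay condition with which Li and Tam bounded the number of ends. No assumption is made on sectional curvature, volume growth or diameter growth. As a consequence, we classify the three-manifolds carrying such metrics and extend the three-dimensional Milnor conjecture to them.

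\tableofcontents

\section{Introduction}

A basic question about open manifolds is whether a lower curvature bound near infinity forces finite topological type. For surfaces, Huber's theorem \cite{Hu} gives a positive answer when the negative part of the curvature is integrable. In higher dimensions, Abresch \cite{Ab} bounded the topology under asymptotically nonnegative sectional curvature. For Ricci curvature the answer is negative in dimensions at least four, even for Ricci-flat metrics \cite{AKL}, and the finiteness theorem of Abresch--Gromoll \cite{AG} requires slow diameter growth and a lower sectional curvature bound.

Dimension three is special. By Schoen--Yau \cite{SY} and G. Liu \cite{Liu}, a complete open three-manifold with $\Ric\ge0$ everywhere is diffeomorphic to $\mathbb R^3$ unless its universal cover splits. In particular its fundamental group is finitely generated, as Milnor conjectured. Other proofs of these statements appear in \cite{Pan,CMS}, and Carron \cite{Car} treats global spectral and integral conditions.

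Much less is known when the curvature condition is imposed only at infinity. Cai \cite{Cai} proved that a manifold with $\Ric\ge0$ outside a compact set has finitely many ends; see also \cite{LiuZ,BZ}. Li--Tam \cite{LT} proved this under a weaker condition, which in dimension three reads
\begin{equation}\label{LT}
\Ric\ge-\lambda(r)g,\qquad \int_0^\infty\lambda(t)\,t^2\,dt<\infty .
\end{equation}
Here $r=\dist(p,\cdot)$ for a fixed point $p$, and $\lambda\ge0$ is continuous and nonincreasing. Very recently the first Betti number was bounded when $\Ric\ge0$ outside a compact set \cite{Betti}. These results do not exclude the Whitehead manifold, an open manifold with fundamental group $\mathbb Z[\frac12]$, or a one-ended infinite connected sum of lens spaces. They leave the following question.

\begin{ques}\label{ques}
Does a complete three-manifold with $\Ric\ge0$ outside a compact set, or more generally with \eqref{LT}, have finite topological type? Is its fundamental group finitely generated?
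\end{ques}

To our knowledge both parts have been open even for compactly supported $\lambda$. We answer them affirmatively.

\begin{theorem}\label{main}
Let $(M^3,g)$ be a complete, connected, noncompact Riemannian manifold satisfying \eqref{LT}. Then $M$ is diffeomorphic to the interior of a compact manifold, each of whose boundary components has nonnegative Euler characteristic.
\end{theorem}

There is no further topological restriction.

\begin{corollary}\label{cor}
For a connected open three-manifold $M$ the following are equivalent:
\begin{enumerate}
\item $M$ has a complete metric satisfying \eqref{LT};
\item $M$ has a complete metric with $\Ric\ge0$ outside a compact set;
\item $M$ is the interior of a compact manifold bounded by spheres, projective planes, tori and Klein bottles.
\end{enumerate}
In particular, each of these conditions implies that $\pi_1(M)$ is finitely presented.
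\end{corollary}

\begin{remark}
Ricci curvature cannot be replaced by scalar curvature, since infinite connected sums of $\mathbb S^2\times\mathbb S^1$ carry complete metrics with $\Sc\ge1$.
\end{remark}

The arguments of \cite{SY,Liu} produce a complete stable minimal surface and then use the curvature condition along all of it. In our setting that surface may pass through the negatively curved region, and no contradiction results. Arguments based on distance functions face another difficulty: the complement of a large ball may have very long bounded components, and separating surfaces need not have small diameter.

Zhou--Zhu \cite{ZZ} met this second difficulty in their work on volume growth under positive bi-Ricci curvature. Their idea is to use a connected $\mu$-bubble as a shield, to estimate its area in place of its diameter, and to view the manifold from a far-away point, so that the relevant geodesics must cross the shield. We apply this idea to topology.

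An \emph{end neighborhood} is a closed, connected, one-ended region $N\subset M$ with compact, connected, smooth boundary. A \emph{shield} is a closed connected surface in the interior of $N$ that separates $\partial N$ from infinity.

\begin{theorem}\label{shield}
Let $M$ be as in Theorem \ref{main} and orientable. Each end has an end neighborhood $N$ such that
\begin{enumerate}
\item either there are spherical shields outside every compact set;
\item or, for all large $R$, the set $N\cap\{R<r<2R\}$ contains a shield which is a $\pi_1$-injective torus of area $o(R^2)$.
\end{enumerate}
\end{theorem}

The second alternative is the hard one. There the area bound yields an essential loop of length $o(R)$ at every scale. If loops from neighboring scales are independent infinitely often, we find a very thin shield. Shortest loops based at a far-away point then gain nothing by travelling deep behind this shield, so they never reach the negative curvature. Sormani's loops-to-infinity argument \cite{So} then shows that the end is a product.

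Otherwise a single loop persists through all scales, and the end is an infinite connected sum of knots. We exclude this by counting harmonic one-forms on finite covers.

\section{Proof of main theorems}

Throughout, $M$ satisfies the hypotheses of Theorem \ref{main}. It has finitely many ends by \cite{LT}. Unless stated otherwise, surfaces are closed, connected, embedded and two-sided. Monotonicity and \eqref{LT} give $\lambda(t)=o(t^{-3})$. Let $\psi$ solve
$$\psi''=\tfrac12\lambda\psi,\qquad \psi(0)=0,\quad\psi'(0)=1 .$$
Then $\psi(t)/t$ increases to a finite limit.

We first absorb the decaying negative curvature by a bounded conformal change, a device used in \cite{CM}. The covering argument below is that of Z.-D. Liu \cite{LiuZ}.

\begin{lemma}\label{conformal}
There is a smooth function $1\le u\le2$ with $\Delta u<-2\lambda(r)u$ outside a compact set $K$. Moreover:
\begin{enumerate}
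\item no complete geodesic of $\hat g=ug$ contained in $M\setminus K$ is free of conjugate points;
\item there is $C$ such that, for large $R$, any two points of a connected subset of $\{R\le r\le2R\}$ are joined in $\{r\ge R/2\}$ by a path of length at most $CR$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Lambda(t)=4\lambda(t)+(1+t)^{-4}$ and
$$w(t)=\int_a^t\psi(s)^{-2}\int_s^\infty\Lambda(\tau)\psi(\tau)^2\,d\tau\,ds,$$
with $a$ so large that $w\le1$. Laplacian comparison gives $\Delta w(r)\le-\Lambda(r)$ weakly on $\{r>a\}$. Choose a smooth $k$ with $4\lambda(r)<k\le\Lambda(r)$, and a smooth exhaustion $\Omega_i$ with $\bar B_a(p)\subset\Omega_0$. The solutions of $\Delta w_i=-k$ on $\Omega_i\setminus\bar\Omega_0$ with zero boundary values increase with $i$ and lie between $0$ and $w(r)$. Take $u=1+\lim w_i$, cut off to equal $1$ near $\bar\Omega_0$.

Write $\varphi=\frac12\log u$. The conformal change formulas give, outside $K$,
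\begin{align*}
\Ric_{\hat g}+\hat\nabla^2\varphi-d\varphi\otimes d\varphi
&=\Ric_g-(\Delta\varphi)g-2\,d\varphi\otimes d\varphi\\
&\ge-\Big(\lambda(r)+\frac{\Delta u}{2u}\Big)g>0 .
\end{align*}
Let $y$ be the trace of a symmetric solution of the Riccati equation along a unit-speed $\hat g$-geodesic in $M\setminus K$. Then $z=y-\varphi'$ satisfies
\begin{equation}\label{riccati}
z'<-\tfrac12y^2-(\varphi')^2\le-\tfrac13z^2 .
\end{equation}
A complete geodesic without conjugate points carries a global Riccati solution, whereas \eqref{riccati} has no solution on $\mathbb R$. This proves (1). The same inequality gives Bishop--Gromov comparison with exponent $4$ for the measure $\mathfrak m=e^{-\varphi}\vol_{\hat g}$, along geodesics that avoid $K$.

For (2) we use $\hat g$-distances and write $\hat r$ for the distance from $p$. Take $b$ with $K\subset\{\hat r<b\}$, and cover $\{\hat r=2b\}$ by $m$ closed sets of diameter less than $b$. To each set associate the \emph{cell} of points reached from $p$ by a minimizing geodesic through that set. Two points $x,y$ of one cell are at distance less than $\hat r(x)+\hat r(y)-3b$. Hence minimizing geodesics between them avoid $K$.

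Fix a small $\delta>0$, and consider disjoint balls of radius $\delta R/2$ centered in $\{R\le\hat r\le3R\}$. Assign each ball to a cell containing at least $1/m$ of its measure. Among the $q$ balls assigned to a cell $A$, let $B$ have least measure. Contract the parts of these balls lying in $A$ toward a point of $A\cap B$ by the factor $\delta/16$. The image lies in $2B$, so
$$\frac qm\Big(\frac\delta{16}\Big)^4\mathfrak m(B)\le\mathfrak m(2B)\le16\,\mathfrak m(B).$$
Thus $\{R\le r\le2R\}$ is covered by a bounded number of balls of radius $\delta R$. Chaining these balls along a connected subset proves (2).
\end{proof}

The next lemma combines $L^2$ harmonic representatives \cite{An} with P. Li's dimension estimate \cite{Li}. What matters for us is the linear dependence on the degree.

\begin{lemma}\label{covers}
Let $N$ be $M$, or a closed connected region of $M$ with compact smooth boundary. There is $C$ such that every connected $d$-sheeted cover $\hat N\to N$ satisfies
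$$\operatorname{rank}\big(H^1_c(\operatorname{int}\hat N;\mathbb R)\to H^1(\hat N;\mathbb R)\big)\le Cd .$$
\end{lemma}

\begin{proof}
Double $N$ and $\hat N$, smoothing $g$ and $u$ near $\partial N$. The rank does not decrease, so we may assume there is no boundary.

Let $\alpha$ be a closed, compactly supported one-form on $\hat N$. Subtracting its projection onto the $L^2$-closure of $dC_c^\infty$ gives a closed and coclosed $L^2$ form $\omega$ cohomologous to $\alpha$. The Bochner formula gives $\Delta|\omega|\ge-\lambda|\omega|$ weakly, away from the smoothing region. Hence $\phi=|\omega|/u$ satisfies
$$\operatorname{div}(u^2\nabla\phi)=u\Delta|\omega|-|\omega|\Delta u\ge0$$
outside the preimage of a fixed compact set.

Let $K'$ be a compact neighborhood of that set, and let $\phi_0$ be the maximum of $\phi$ on the preimage of $K'$. Then $(\phi-\phi_0)_+$ is a nonnegative $L^2$ subsolution on all of $\hat N$. By the Caccioppoli inequality and completeness it is constant, hence zero. Interior estimates on evenly covered balls now give
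$$\sup_{\hat N}|\omega|^2\le C_1\int_{\hat U}|\omega|^2 .$$
Here $\hat U$ is the preimage of a fixed bounded neighborhood $U$ of $K'$, and $C_1$ is independent of the cover. If $\omega_1,\dots,\omega_q$ are such forms, orthonormal in $L^2(\hat U)$, it follows that $\sum|\omega_i|^2\le3C_1$ pointwise. Integrating gives $q\le3C_1d\vol(U)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shield}]
Suppose every neighborhood of the end contains a surface and a loop meeting it transversely in one point. We could then choose infinitely many mutually disjoint such pairs, contradicting Lemma \ref{covers} for $M$. So some neighborhood contains no such pair.

In this neighborhood every surface separates. Consequently, if a large compact connected smooth region is removed, the remaining unbounded component has connected boundary. We obtain an end neighborhood $N\subset M\setminus(K\cup\{p\})$ in which every surface separates. Each surface in $N$ is then a shield or bounds a compact region, and
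\begin{equation}\label{H2}
H_2(N;\mathbb Z)\cong\mathbb Z\quad\text{is generated by any shield.}
\end{equation}
Write $N_\Sigma$ for the closed unbounded side of a shield $\Sigma$. These properties persist when we \emph{shrink} $N$ to $N_\Sigma$.

\medskip
{\it 1. Comparison along rays.} Let $J(\theta,t)$ be the volume density in polar coordinates at $p$, set equal to zero past the cut locus. Since $J/\psi^2$ is nonincreasing, the limit $a(\theta)=\lim_{t\to\infty}J(\theta,t)/t^2$ exists. Moreover $J(\theta,t)\ge(1-o(1))a(\theta)t^2$, uniformly in $\theta$. Let $\Theta$ be the set of directions of rays that eventually lie in $N$, and put $v=\int_\Theta a$. By dominated convergence,
\begin{equation}\label{density}
\int_{\mathbb S^2}\big|J(\theta,t)\mathbf 1_N(\exp_pt\theta)-a(\theta)t^2\mathbf 1_\Theta(\theta)\big|\,d\theta=o(t^2).
\end{equation}

Every ray in $\Theta$ crosses every shield. Away from the cut locus, radial projection from a surface to $\mathbb S^2$ has Jacobian at most $1/J$. The area formula therefore gives
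\begin{equation}\label{lower}
\int_\Sigma r^{-2}\ge v-o(1)
\end{equation}
for shields $\Sigma\subset\{r\ge R/2\}$, as $R\to\infty$.

Next fix $L$. Let $\Omega\subset N\cap\{r\le(2+L)R\}$ be a smooth region containing $N\cap\{r\le R/2\}$, and write $\partial\Omega$ for its boundary in the interior of $N$. Let $t(\theta)$ be the last time at which the ray with direction $\theta\in\Theta$ meets $\partial\Omega$. Then \eqref{density} and the area formula give
\begin{equation}\label{calibration}
\begin{split}
\int_\Omega\frac2r&\le\int_\Theta a(\theta)t(\theta)^2\,d\theta+o(R^2)\\
&\le(1+o(1))\area(\partial\Omega)+o(R^2).
\end{split}
\end{equation}

\medskip
{\it 2. The $\mu$-bubble and its area.} Choose a smooth $\rho$ with $|\rho-r|\le1$ and $|\nabla\rho|\le1.1$. Fix $L\ge\frac12$. After an arbitrarily small change of $R$, both $R$ and $(1+L)R$ are regular values of $\rho$. On $N\cap\{R<\rho<(1+L)R\}$ put
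$$h=\tfrac32\,\mu\cot\big(\mu(\rho-R)\big),\qquad\mu=\frac\pi{LR}.$$
In the rest of this proof, $C$ denotes constants independent of $L$ and $R$. By \eqref{density} and the coarea formula, there is $t_0\in[1.1R,1.2R]$ such that $\Omega_0=N\cap\{\rho<t_0\}$ is smooth and $\area(\partial\Omega_0)\le(Cv+o(1))R^2$.

By \cite[Proposition 2.1]{Zhu}, the functional
$$\area(\partial\Omega)-\int(\mathbf 1_\Omega-\mathbf 1_{\Omega_0})\,h$$
has a smooth minimizer $\Omega$ among sets that agree with $\Omega_0$ outside a compact subset of the band. Since $h\ge0$ where $\rho\le t_0$,
$$\area(\partial\Omega)\le\area(\partial\Omega_0)+\int_{\Omega\setminus\Omega_0}h_+ .$$
We have $h\le\frac32(\rho-R)^{-1}$. Thus $h\le15/R$ where $\rho\ge t_0$, and $h\le\frac45\cdot\frac2r$ where $\rho\ge20R$, for large $R$. Use \eqref{density} on $\{\rho\le20R\}$ and \eqref{calibration} on the rest. After absorbing the area term we obtain
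\begin{equation}\label{area}
\area(\partial\Omega)\le(Cv+o(1))R^2 .
\end{equation}

\medskip
{\it 3. Its genus.} By \eqref{H2}, some component $\Sigma$ of $\partial\Omega$ is a shield. Its mean curvature is $h$, and stability with test function $1$ gives
$$\int_\Sigma\big(|A|^2+\Ric(\nu,\nu)+\partial_\nu h\big)\le0 .$$
By the Gauss equation,
$$|A|^2+\Ric(\nu,\nu)=h^2-2K_\Sigma+\big(\Sc-\Ric(\nu,\nu)\big)\ge h^2-2K_\Sigma-2\lambda(r).$$
Also
$$h^2-|\nabla h|\ge0.6\,\mu^2\csc^2\big(\mu(\rho-R)\big)-\tfrac94\mu^2\ge\frac1{2r^2}-\tfrac94\mu^2 .$$
Gauss--Bonnet, \eqref{lower} and \eqref{area} now yield
$$4\pi\chi(\Sigma)\ge\Big(\frac12-\frac C{L^2}\Big)v-o(1).$$

If $v>0$, a large $L$ gives spherical shields for all large $R$. If $v=0$, take $L=\frac12$ and replace $R$ by $1.2R$. This gives a shield in $\{R<r<2R\}$ of genus at most one and area $o(R^2)$.

If alternative (1) fails, then $v=0$, and we may shrink $N$ so that it contains no spherical shield. Every toroidal shield is then $\pi_1$-injective. Otherwise the loop theorem would compress it to a homologous sphere, which would be a shield.
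\end{proof}

\begin{lemma}\label{free}
Let $N$ be as in Theorem \ref{shield}, and let $N'$ be a connected finite cover of $N$. There is an upper bound on the integers $q$ for which $\pi_1(N')$ surjects onto a free product $\pi_1(Q_1)*\dots*\pi_1(Q_q)$, where the $Q_i$ are closed connected three-manifolds different from $\mathbb S^3$.
\end{lemma}

\begin{proof}
By geometrization \cite{Pe} and residual finiteness \cite{He2}, each $\pi_1(Q_i)$ has a nontrivial finite quotient $F_i$. Put $d=\prod|F_i|$. The kernel of $F_1*\dots*F_q\to\prod F_i$ is free of rank
$$1+d\Big(q-1-\sum|F_i|^{-1}\Big)\ge d\Big(\frac q2-1\Big).$$
So the corresponding $d$-sheeted cover $\hat N$ of $N'$ has at least $d(q/2-1)$ independent classes in $H^1(\hat N;\mathbb R)$.

These classes remain independent on the preimage $W$ of the region between $\partial N$ and a sufficiently distant shield of genus at most one. We have $b_1(\partial W)\le Cd$, with $C$ depending only on $N'$. A class on $W$ that vanishes on $\partial W$ has a representative supported in the interior of $W$. Lemma \ref{covers} therefore gives $d(q/2-1-C)\le C'd$, which bounds $q$.
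\end{proof}

We also need to transport short loops. Let $\tilde N$ be the universal cover of $N$, and lift $r$ to it.

\begin{lemma}\label{transport}
Given $\delta,C>0$, there is $\delta'>0$ such that the following holds for large $R$. Suppose $y_1,y_2\in\tilde N$ are joined to $z$ in $\{r\ge R/2\}$ by paths of length at most $CR$. If a deck transformation $\gamma$ moves $z$ by at most $\delta'R$, then some positive power of $\gamma$ moves both $y_1$ and $y_2$ by at most $\delta R$.
\end{lemma}

\begin{proof}
Let $X$ be the set of points joined to $z$ in $\{r\ge R/4\}$ by a path of length at most $(C+1)R$. Apply Bishop--Gromov successively to balls of radius $R/50$, increasing the path length by $R/100$ at each step. This covers $X$ by $m=m(\delta,C)$ sets of diameter at most $\delta R$.

Take $\delta'=1/(4m^2)$. Then $(\gamma^jy_1,\gamma^jy_2)\in X\times X$ for $0\le j\le m^2$. Two of these pairs, with indices $j<j'$, lie in the same product of covering sets. The power $\gamma^{j'-j}$ has the required property.
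\end{proof}

Finally we recall three standard facts; see \cite[Theorem 10.2]{He} and \cite[Chapters VI, VIII, IX]{Ja}. Let $P$ be a compact, connected, orientable, irreducible three-manifold bounded by two incompressible tori. A \emph{spanning annulus} is an embedded incompressible annulus joining the two tori.
\begin{enumerate}
\item[(T1)] If the fundamental group of one boundary torus surjects onto $\pi_1(P)$, then $P\cong\mathbb T^2\times I$.
\item[(T2)] If essential loops on the two tori are freely homotopic in $P$, then $P$ has a spanning annulus.
\item[(T3)] If $P\not\cong\mathbb T^2\times I$, then all spanning annuli have the same slope on each boundary torus. Indeed, they are vertical in the Seifert piece containing $\partial P$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
Assume first that $M$ is orientable. We show that each end has a neighborhood diffeomorphic to $\mathbb S^2\times[0,\infty)$ or $\mathbb T^2\times[0,\infty)$. Let $N$ be the neighborhood constructed in the proof of Theorem \ref{shield}.

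In alternative (1), take disjoint spherical shields going to infinity. The regions between consecutive ones are twice-punctured closed manifolds, whose fundamental groups are free factors of $\pi_1(N)$. By Lemma \ref{free}, all but finitely many of these regions are $\mathbb S^2\times I$. The end is therefore a product.

From now on, suppose $N$ has no spherical shield, so that alternative (2) holds. Every sphere in $N_\Sigma$ bounds a compact region of $N_\Sigma$. If no $N_\Sigma$ with $\Sigma$ a torus were irreducible, there would be infinitely many disjoint such regions that are not balls. This contradicts Lemma \ref{free}. So we may shrink $N$ to be irreducible, with incompressible torus boundary. By the sphere theorem $N$ is aspherical. Hence $G=\pi_1(N)$ is torsion-free of cohomological dimension at most two.

By the generalized Margulis lemma \cite{KW} (see also \cite{BGT}), there is $\varepsilon\in(0,\frac1{100})$ with the following property. For $r(x)$ large, the subgroup $\Gamma_x\subset\pi_1(N,x)$ generated by loops of length at most $3\varepsilon r(x)$ is virtually nilpotent. It is also finitely generated, and its cohomological dimension is at most two. Therefore
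\begin{equation}\label{margulis}
\Gamma_x\ \text{is trivial, $\mathbb Z$, $\mathbb Z^2$, or the Klein bottle group.}
\end{equation}
In particular, squares of elements of $\Gamma_x$ commute.

Fix a ray $\sigma$ from $p$ that eventually lies in $N$, and a lift $\tilde\sigma$ of its tail. For large $k$ put $R_k=2^k$, and let $T_k\subset\{R_k<r<2R_k\}$ be a toroidal shield of area $o(R_k^2)$. By Loewner's inequality, $T_k$ contains an essential loop of length $o(R_k)$.

The set $T_k\cup\sigma([R_k,2R_k])$ is connected. Apply Lemmas \ref{conformal}(2) and \ref{transport}, letting $\delta\to0$ slowly. We obtain $\gamma_k\in G\setminus\{1\}$ such that
\begin{itemize}
\item $\gamma_k$ is conjugate into $\pi_1(T_k)$;
\item $\gamma_k$ moves both $\tilde\sigma(R_k)$ and $\tilde\sigma(R_{k+1})$ by $o(R_k)$.
\end{itemize}
By \eqref{margulis}, the group $\langle\gamma_{k-1}^2,\gamma_k^2\rangle$ is $\mathbb Z$ or $\mathbb Z^2$ for large $k$.

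\bigskip
{\it Case 1. This group is $\mathbb Z^2$ for infinitely many $k$.}

\medskip
{\it 1. A thin shield.} We claim that for every $\eta\in(0,\frac1{100})$ and all large such $R=R_k$, there is a shield in $\{r\ge R\}$ of diameter at most $\eta R$.

Suppose not. Fix a large integer $n$ and put $s=R/(100n)$. For $1\le i\le n$, a component of a regular level set of $\rho$ is a shield contained in $\{|r-R-is|\le2\}$. This shield meets $\sigma$, is connected, and has diameter greater than $\eta R$. So it contains points at distances $0,s,2s,\dots$, up to $\eta R/2$, from an intersection point with $\sigma$. Altogether we find at least $50\eta n^2$ points of $B_{R/50}(\sigma(R))$ that are mutually $s/2$-separated. Lift each of them to a point $y\in B_{R/50}(\tilde\sigma(R))$.

By Lemma \ref{transport}, two independent elements of our $\mathbb Z^2$ move $y$ by at most $s$. We use a device of Gromov \cite{Gr}. Among the finitely many independent pairs moving $y$ by at most $2s$, choose $(\alpha,\beta)$ with largest absolute determinant. Then every nontrivial element of $\langle\alpha,\beta\rangle$ moves $y$ by more than $s$. Otherwise its square could replace $\alpha$ or $\beta$ and increase the determinant.

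The $n^2$ points $\alpha^i\beta^jy$, $0\le i,j<n$, are thus $s$-separated and lie within $R/25$ of $y$. Varying $y$, we obtain at least $50\eta n^4$ points of $B_{R/10}(\tilde\sigma(R))$ that are $s/2$-separated. Bishop--Gromov allows at most $Cn^3$ such points, with $C$ universal. This is a contradiction for large $n$, and the claim follows.

Now fix a distant shield $S$ and a point $x\in S$ such that, with $R=r(x)$,
$$D:=\diam S\le\varepsilon R/20 .$$
Subdivide a loop and join the division points to $x$ by minimizing geodesics. This shows that $\Gamma_x$ contains the class of every loop at $x$ in $\bar B_{\varepsilon R}(x)$, in particular of every loop in $S$.

Since $N$ is aspherical, the inclusion $S\to N$ factors up to homotopy through $K(\Gamma_x,1)$. By \eqref{H2} and \eqref{margulis}, this space is a torus and $S$ maps to it with degree $\pm1$. Hence $\pi_1(S,x)$ surjects onto $\Gamma_x$. Subdividing once more, we conclude that
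\begin{equation}\label{short}
\Gamma_x\ \text{is generated by loops in $\bar B_D(x)$ of length at most $3D$.}
\end{equation}

\medskip
{\it 2. The view from far away.} Let $T$ be a toroidal shield in the interior of $N_S$, and put $U=N_S\cup\bar B_{\varepsilon R}(x)$. For $q\in N_T$, let $H_q\subset\pi_1(N,q)$ be the image of $\pi_1(N_T,q)$. We claim that every loop in $U$ based at $q$ has its class in $H_q$.

If this fails for one $q$, it fails for all $q\in N_T$. Let $c_q$ be a $\hat g$-shortest loop in the closed set $U$, based at $q$, whose class is not in $H_q$. It must meet $T$. We show that $c_q$ stays in the open set $N_S\cup B_{\varepsilon R/2}(x)$.

Otherwise $c_q$ has a subarc in $\bar B_{\varepsilon R}(x)$, with endpoints on $S$, of length at least $\varepsilon R-2D$. Join these endpoints to $x$ by minimizing $g$-geodesics. This writes $c_q\simeq c_1ec_2$, where $e$ is a loop at $x$ with $[e]\in\Gamma_x$.

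Let $w$ be the constant loop or a generator from \eqref{short}. Since $g\le\hat g\le2g$ and $10D<\varepsilon R-2D$, the loop $c_1wc_2\subset U$ is $\hat g$-shorter than $c_q$. Its class therefore lies in $H_q$. Thus $[c_1c_2]\in H_q$, and
$$[c_1wc_1^{-1}]=[c_1wc_2][c_1c_2]^{-1}\in H_q$$
for every generator $w$. It follows that $[c_q]=[c_1ec_1^{-1}][c_1c_2]\in H_q$, a contradiction.

So $c_q$ minimizes length among all nearby curves with the same endpoints. It is therefore a $\hat g$-geodesic without interior conjugate points. Center its parameter at a point of $T$ and let $q\to\infty$. A subsequence converges to a complete $\hat g$-geodesic in $U\subset M\setminus K$ without conjugate points. This contradicts Lemma \ref{conformal}(1) and proves the claim.

Let $T'$ be a toroidal shield beyond $T$, and let $P$ be the region between them. Since $\pi_1(N_T)$ injects into $G$, the claim for $T'$ shows that $\pi_1(N_{T'})$ surjects onto
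$$\pi_1(N_T)=\pi_1(P)*_{\pi_1(T')}\pi_1(N_{T'}).$$
Hence $\pi_1(P)=\pi_1(T')$, and $P\cong\mathbb T^2\times I$ by (T1). The end is a product.

\bigskip
{\it Case 2. The group $\langle\gamma_{k-1}^2,\gamma_k^2\rangle$ is cyclic for all large $k$.}

\medskip
For all large $k<l$, the elements $\gamma_k$ and $\gamma_l$ have a common nontrivial power. So essential loops on $T_k$ and $T_l$ are freely homotopic in $N$. Make the homotopy transverse to the two tori, and remove its trivial circles of intersection using incompressibility. A subannulus then joins $T_k$ to $T_l$ within the region between them. By (T2), this region has a spanning annulus.

Suppose the end is not a product. After discarding some tori and renumbering, we may assume that $\partial N=T_0$ and that no region $P_k$ between $T_{k-1}$ and $T_k$ is a product.

After removing trivial circles of intersection with $T_k$, a spanning annulus of $P_k\cup P_{k+1}$ contains spanning annuli of both $P_k$ and $P_{k+1}$. Their boundaries on $T_k$ are parallel. By (T3), we can therefore choose spanning annuli $A_k\subset P_k$ whose boundaries match. Let $f$ be their common core curve.

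A regular neighborhood of $\partial P_k\cup A_k$ is the product of a pair of pants with a circle, with fiber $f$. The closure $Y_k$ of its complement is connected and is bounded by one torus. Thus
\begin{equation}\label{sum}
N=(Z\times\mathbb S^1)\cup Y_1\cup Y_2\cup\cdots,
\end{equation}
where $Z$ is a half-infinite cylinder with a sequence of open disks removed. Let $Q_k$ be the Dehn filling of $Y_k$ along $f$. The group $\pi_1(Z)$ is free on the initial boundary circle and the loops around the removed disks. Van Kampen's theorem gives
$$G/\langle\!\langle f\rangle\!\rangle\cong\mathbb Z*\pi_1(Q_1)*\pi_1(Q_2)*\cdots .$$

By Lemma \ref{free}, all but finitely many $Q_k$ are $\mathbb S^3$. Shrinking $N$, we may assume that all are. Then $Y_k$ is the exterior of a knot in $\mathbb S^3$ with meridian $f$. This knot is nontrivial because $P_k$ is not a product.

The homomorphisms $\pi_1(Y_k)\to\mathbb Z/2$ sending $f$ to $1$ extend to $G$, again because $\pi_1(Z)$ is free on the loops above. Let $N'$ be the resulting double cover. It has a decomposition of the form \eqref{sum} with fiber $f^2$. Its Dehn fillings $Q_k'$ are the double branched covers of our knots.

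By Waldhausen's theorem \cite{Wa}, the double branched cover of a nontrivial knot is not $\mathbb S^3$. Yet $\pi_1(N')$ surjects onto $\pi_1(Q_1')*\dots*\pi_1(Q_q')$ for every $q$. This contradicts Lemma \ref{free} and completes the orientable case.

\bigskip
{\it Non-orientable manifolds.} The orientation cover $M'$ satisfies \eqref{LT}, with $\lambda(t)$ replaced by $\lambda((t-c)_+)$ for some $c$. An end of $M$ with an orientable neighborhood lifts diffeomorphically, so it is a product. Any other end is covered by a single end $F\times[0,\infty)$ of $M'$, with $F=\mathbb S^2$ or $\mathbb T^2$.

Let $U$ be a small neighborhood of such an end, with preimage in this product. Cut off the end by a closed two-sided surface, possibly disconnected, far out in $U$. The fundamental group of each component has finite image in $\pi_1(U)$ if $F=\mathbb S^2$, and virtually abelian image if $F=\mathbb T^2$. Compressions in $U$ preserve this property. By the loop theorem we may thus assume that all components are $\pi_1$-injective. One of them, say $\Sigma$, has odd intersection number with a ray from $p$ into the end.

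The preimage of $\Sigma$ is connected. Indeed, if it had two components, the deck involution would exchange them. Both or neither would then cut off the end of $M'$, making the intersection number even. Hence the preimage is a copy of $F$ cutting off the end, and it is isotopic to a slice of $F\times[0,\infty)$.

Letting $U$ shrink, we divide the end into regions doubly covered by $F\times I$, with each boundary component preserved by the deck involution. These regions are products, by \cite{Liv} if $F=\mathbb S^2$ and by \cite[Theorem 10.2]{He} if $F=\mathbb T^2$. So the end is the product of $[0,\infty)$ with a projective plane or a Klein bottle.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Clearly (2) implies (1), and (1) implies (3) by Theorem \ref{main}. Each surface in (3) has a metric of constant nonnegative curvature. Put the product metric on each end and extend it arbitrarily over the compact part; this gives (2). Finally, the fundamental group of a compact manifold is finitely presented.
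\end{proof}

\end{document}
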